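\documentclass[a4paper,11pt]{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate,parskip}
\usepackage[margin=2.1cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Cc}{\mathcal C}

\title{Exponential mixing and monomer deconfinement\\ in the dimer model with non-bipartite weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Huse, Krauth, Moessner and Sondhi conjectured that close-packed dimers have no extended critical phase on non-bipartite lattices. In three dimensions they found numerically a liquid, in which correlations decay exponentially and monomers are deconfined.

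We prove that this liquid occurs on $\Z^d$, in every dimension $d\ge2$, for all sufficiently spread-out weights of finite range. The Gibbs measure is unique, and boundary conditions are forgotten exponentially fast. For translation-invariant weights, the monomer correlation converges exponentially fast to a positive constant. The $2^d$ parity sectors of the torus are asymptotically equally likely and locally indistinguishable.

The proofs use neither planarity nor reflection positivity.
\end{abstract}

\section{Introduction}

A perfect matching of a bipartite graph defines a conserved integer-valued flow. When the graph has odd cycles, only the parity of this flow survives. The loss of the conservation law is expected to change the large-scale behaviour of the dimer model completely.

This paper determines that behaviour for a broad class of non-bipartite weights on $\Z^d$, in all dimensions $d\ge2$.

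\paragraph{Bipartite and non-bipartite lattices.}
The expected picture was formulated by Huse, Krauth, Moessner and Sondhi \cite{HKMS}. Dimers on the cubic lattice should be critical, with dipolar correlations. They conjectured that extended critical phases occur only on bipartite lattices, and their simulations of the face-centred cubic lattice showed exponential decay in what they called an exponentially deconfined phase. In such a phase, separating two monomers costs a bounded free energy although local observables have a finite correlation length. It is the classical counterpart of the $\Z_2$ liquid of quantum dimer models \cite{MS}. For non-planar models in two dimensions, numerical evidence of the same phenomenon appears in \cite{SM}.

\paragraph{Earlier rigorous work.}
On the triangular lattice, the liquid can be analysed with Pfaffians \cite{FMS,BE}. Certain special lattices reduce to a free parity model or to the Ising model \cite{MSP,HKMS}. At positive monomer activity, correlations decay exponentially for general weights \cite{HL,vdB,Q}, but the rates obtained vanish at close packing.

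Most of the work on non-planar close-packed dimers concerns bipartite graphs. It includes positivity of monomer correlations for $d\ge3$ \cite{T}, their decay on two-dimensional slabs \cite{TW}, weakly non-planar perturbations \cite{GRT} and large deviations \cite{CSW}.

The work closest to ours is that of Klippel, Taggi and Wu \cite{KTW}, who introduce general, possibly non-bipartite, weights. They prove that the monomer correlation is positive on average and along the axes, provided that the weights are OS-positive and that the Green function of the associated random walk is small. The latter condition excludes finite-range weights in dimension two. Moreover, such a lower bound holds for bipartite and non-bipartite weights alike, so it does not distinguish the two phases.

\paragraph{Main results.}
We consider weights of large but finite range. Theorem~\ref{thm:mixing} shows that the influence of an arbitrary boundary condition decays exponentially, also in the presence of monomers. This gives uniqueness of the Gibbs measure and exponential decay of correlations. Theorem~\ref{thm:deconf} shows that the monomer correlation converges to a positive constant at an exponential rate. Theorem~\ref{thm:sectors} establishes the degeneracy of the $2^d$ parity sectors on the torus. Together they give the defining features of the liquid phase.

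The range has to be large, so the nearest-neighbour face-centred cubic lattice of \cite{HKMS} is not covered. We list the limitations in Section~\ref{sect:examples}.

\paragraph{Proof techniques.}
Following van den Berg \cite{vdB}, we compare two independent matchings by exchanging their colours along alternating paths. In his setting these paths are short because they end at monomers. At close packing they need not be short, and we cut them in a different way.

In a graph with triangles, a vertex can be taken out of one alternating path and inserted into another. This changes the parity of both paths. After averaging over such rearrangements in a small cell, the colours on the two sides of some of the paths become independent, apart from a single parity constraint for the whole cell. The result is an exact representation of the colours by a uniform solution of a system of parity equations (Proposition~\ref{prop:rep}). For spread-out weights, neighbouring cells are joined in this system with high probability. They form a percolating network, which absorbs any long alternating path.

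The splitting of a weight into a constant part and a remainder is modelled on the Edwards--Sokal coupling \cite{ES}. That a connected barrier decouples a uniform even subgraph is familiar from the Ising model; see \cite{GJ,HKK}, and \cite{DGR} for a related mixing argument. Lemma~\ref{lem:switch} uses the switching method for random graphs \cite{MW}.

\section{Definitions}

Let $w=(w_{x,y})_{x,y\in\Z^d}$ be symmetric and non-negative, with $w_{x,x}=0$. An \emph{edge} is a pair $\{x,y\}$ with $w_{x,y}>0$.

\subsection{Dimer model}

\begin{defn}[Dimer model]
For a finite set $V$, let $Z_V$ be the sum of $\prod_{\{x,y\}\in\omega}w_{x,y}$ over the perfect matchings $\omega$ of $V$. If $Z_V>0$, let $\P_V$ be the corresponding probability measure. The edges of $\omega$ are called dimers.
\end{defn}

Both boundary conditions and monomers are encoded in the set $V$. Conditionally on the dimers that are not contained in a given set, the remaining dimers have law $\P_W$, where $W$ is the set of vertices left uncovered. A \emph{Gibbs measure} is a probability measure on perfect matchings of $\Z^d$ with this property for every finite set.

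\begin{defn}[Spread-out weights]
Fix a norm $\|\cdot\|$ on $\mathbb R^d$ and a constant $\kappa\ge1$. The weights are \emph{$\ell$-spread-out} if
\begin{enumerate}[(i)]
\item $w_{x,y}\le\kappa$ for all $x,y$, and $w_{x,y}=0$ if $\|x-y\|>\ell$;
\item $w_{x,y}\ge1$ if $0<\|x-y\|\le 2\ell/3$.
\end{enumerate}
\end{defn}

Multiplying $w$ by a constant does not change $\P_V$, so the normalisation in (ii) is immaterial. We write $\bar\ell:=\max\{|x|_\infty:\|x\|\le\ell\}$.

\subsection{Monomer correlation and parity sectors}

When $w$ is translation invariant, we also consider the torus $\T_L=(\Z/L\Z)^d$, with $L$ even and $L\ge100\bar\ell$. We write $\P_L$ for the dimer measure on $\T_L$.

\begin{defn}[Monomer correlation]
For $x\in\T_L\setminus\{0\}$, set $\Cc_L(x):=Z_{\T_L\setminus\{0,x\}}/Z_{\T_L}$.
\end{defn}

\begin{defn}[Parity sector]
The sector of a perfect matching $\omega$ of $\T_L$ is the vector $\Phi(\omega)\in\F_2^d$ whose $i$-th coordinate is the parity of the number of dimers crossing the hyperplane $\{x_i=1/2\}$.
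\end{defn}

Every layer of the torus has an even number of vertices. Hence $\Phi$ does not change if the hyperplanes are translated by integers.

\section{Main results}

Fix $d\ge2$, the norm and $\kappa$. Let $B_R:=\{x:|x|_\infty\le R\}$, and let $\omega_R$ be the set of dimers of $\omega$ that touch $B_R$.

\subsection{Exponential mixing}

\begin{thm}[Exponential mixing]\label{thm:mixing}
There exist $\ell_0,C,c>0$, depending only on $d$, $\|\cdot\|$ and $\kappa$, such that the following holds for all $\ell$-spread-out weights with $\ell\ge\ell_0$. Let $R\ge1$, and let $V,V'\subset\Z^d$ be finite sets with $Z_V,Z_{V'}>0$ and
\[
V\cap B_R=V'\cap B_R\supset B_R\setminus B_{R/2}.
\]
Then the laws of $\omega_{R/2}$ under $\P_V$ and $\P_{V'}$ are at total variation distance at most
\[
\delta_R:=CR^d\exp\bigl(-cR/\ell^{d+1}\bigr).
\]
\end{thm}

Translation invariance is not assumed, and the two systems may share an arbitrary set of monomers inside $B_{R/2}$.

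\begin{cor}[Uniqueness and decay of correlations]\label{cor:unique}
Under the same assumptions on $w$, there is exactly one Gibbs measure $\mu$. If $F$ is a function of $\omega_{R/2}$ and $G$ is a function of the dimers not contained in $B_{R+\bar\ell}$, then
\[
|\mu(FG)-\mu(F)\mu(G)|\le2\|F\|_\infty\|G\|_\infty\,\delta_R .
\]
If $w$ is translation invariant, then $\P_L$ converges locally to $\mu$.
\end{cor}

\subsection{Deconfinement and parity sectors}

\begin{thm}[Deconfinement]\label{thm:deconf}
Let $w$ be translation invariant and $\ell$-spread-out, with $\ell\ge\ell_0$. There exist $\lambda,C,c>0$, depending on $w$, such that for all $L$ and all $x\in\T_L\setminus\{0\}$,
\[
\Cc_L(x)\ge c,\qquad |\Cc_L(x)-\lambda|\le Ce^{-c|x|_1},
\]
where $|x|_1$ is the distance to the origin on the torus.
\end{thm}

This includes $d=2$, where the monomer correlation of the nearest-neighbour model tends to zero.

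\begin{thm}[Degeneracy of the parity sectors]\label{thm:sectors}
Under the assumptions of Theorem~\ref{thm:deconf}, there exist $C,c>0$ such that, for all $L$ and all $\phi\in\F_2^d$,
\begin{equation}\label{eq:sectors}
\bigl|\P_L(\Phi=\phi)-2^{-d}\bigr|\le C\exp\bigl(-c(L/\ell)^{d-1}\bigr).
\end{equation}
Moreover, the laws of $\omega_{L/8}$ under $\P_L(\,\cdot\mid\Phi=\phi)$ and under $\mu$ are at total variation distance at most $\delta_{L/4}$.
\end{thm}

\subsection{Examples}\label{sect:examples}

The theorems apply to the following weights once $\ell$ is large.
\begin{enumerate}[(A)]
\item \emph{Uniform weights} on all pairs within distance $\ell$. Since the norm is arbitrary, $\Z^d$ may be replaced by any Bravais lattice, such as the triangular or the face-centred cubic lattice.
\item \emph{Smooth profiles} $w_{x,y}=W((x-y)/\ell)$ for $x\ne y$, where $W$ is even, bounded, supported in the closed unit ball, and continuous and positive in its interior.
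\item \emph{Nearly bipartite weights}: among pairs within distance $\ell$, give weight $1$ to those of opposite parity and a fixed weight $t>0$, however small, to the others. Here $\ell_0$ depends on $t$.
\item \emph{Disordered weights} taking arbitrary values in $[1,\kappa]$ on the pairs within distance $\ell$ (Theorem~\ref{thm:mixing} and Corollary~\ref{cor:unique} only).
\end{enumerate}
We do not compute $\ell_0$. Our results say nothing about short-range non-bipartite weights, such as the first- and second-neighbour weights of \cite{KTW}, or about weights of infinite range. We expect the true correlation length to be of order $\ell$, rather than $\ell^{d+1}$.

\subsection{Paper organisation and notation}

Section~\ref{sect:rep} constructs the parity representation, and Section~\ref{sect:good} shows that most cells are joined to their neighbours. Theorems~\ref{thm:mixing}, \ref{thm:deconf} and~\ref{thm:sectors} are proved in Sections~\ref{sect:mixing}, \ref{sect:deconf} and~\ref{sect:sectors}.

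\paragraph{Notation.}
Except in Section~\ref{sect:deconf}, the positive constants $c,C$ depend only on $d$, $\|\cdot\|$ and $\kappa$, and may change from line to line. We always assume that $\ell$ is large in terms of these data. Two points of $\Z^d$ are \emph{$*$-adjacent} if they are at $\ell^\infty$ distance one.

\section{The parity representation}\label{sect:rep}

Let $V,V'$ be finite subsets of $\Z^d$, or let $V=V'=\T_L$. Sample $\omega\sim\P_V$ and $\omega'\sim\P_{V'}$ independently, and colour their dimers blue and red, respectively. An edge used by both carries two parallel dimers. We write $\P$ for the joint law of $(\omega,\omega')$ and of the auxiliary variables introduced below.

\subsection{Cells and passages}

Let $m:=\lfloor\delta\ell\rfloor$ and $n:=m^d$, where $\delta>0$ is a small constant. The \emph{cells} of $\Z^d$ are the cubes $mb+\{0,\dots,m-1\}^d$, $b\in\Z^d$. On the torus, cut $\Z/L\Z$ into $\lfloor L/m\rfloor$ intervals with lengths in $[m,2m]$, and let the cells be their products. Two cells are \emph{adjacent} if they share a face. We choose $\delta$ so that the union of two adjacent cells has $\|\cdot\|$-diameter at most $\ell/20$.

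For a cell $Q$, set
\[
\widehat Q:=\{a:\ \|a-x\|\le2\ell/3\text{ for all }x\in Q\}.
\]
This set contains $Q$ and the adjacent cells, and $|\widehat Q|\le Cn$. Each vertex belongs to at most $K$ of the sets $\widehat Q$, where $K$ is a constant. By assumption (ii),
\begin{equation}\label{eq:heavy}
w_{a,x}\ge1\qquad\text{for }a\in\widehat Q,\ x\in Q,\ a\ne x.
\end{equation}
The \emph{midpoint cell} of an edge $\{a,b\}$ is the cell $Q$ containing the coordinatewise integer part of its midpoint. All points of $Q$ are within distance $3\ell/5$ of $a$ and of $b$, so $a,b\in\widehat Q$.

Fix a family of \emph{active} cells, each satisfying $\widehat Q\subset V\cap V'$. Put $\bar w:=\min\{1,w\}$ and $\theta:=1/(2K)$. We add three layers of randomness.

\paragraph{Ports.}
Each $x\in V\cap V'$ has two ports, numbered $0$ and $1$, and an independent uniform variable $\sigma_x\in\F_2$. Identify blue with $0$ and red with $1$. Port $i$ has colour $\sigma_x+i$ and is attached to the dimer of that colour at $x$. A vertex of $V\triangle V'$ has a single port, whose colour is deterministic. Ports allow us to record the superposition of $\omega$ and $\omega'$ without its colours.

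\paragraph{Labels.}
Independently, each dimer $\{a,b\}$ receives at most one label. For each active $Q$ with $a,b\in\widehat Q$, it receives the label $Q$ with probability $\theta\bar w_{a,b}/w_{a,b}$. Thus each available label has probability at least $p:=\theta/\kappa$, and the dimer is unlabelled with probability at least $1/2$. In the joint law, a dimer labelled $Q$ has weight $\theta\bar w_{a,b}$.

\paragraph{Passages.}
A vertex $x\in Q$ is \emph{inner} if both of its dimers are labelled $Q$. A \emph{passage} of $Q$ is a sequence $a,x_1,\dots,x_k,b$, with $k\ge0$, of vertices joined by consecutive dimers labelled $Q$, such that $x_1,\dots,x_k$ are inner and $a,b$ are not. A passage with $k=0$ is declared \emph{flexible}. A passage with $k\ge1$ is declared flexible with probability $\bar w_{a,b}$, independently of everything else. The ends of a flexible passage are therefore distinct.

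By \eqref{eq:heavy}, the weight of a flexible passage in the joint law is
\begin{equation}\label{eq:passage}
\theta^{k+1}\,\bar w_{a,b}\qquad\text{for every }k\ge0.
\end{equation}

\subsection{The skeleton}

Replace each flexible passage by a single edge joining its two end ports, and delete its inner vertices. All other dimers are kept, with their labels, and are called \emph{rigid}. Let $I_Q$ be the set of vertices deleted from $Q$.

The \emph{skeleton} $\mathcal S$ consists of the resulting uncoloured matching of ports, together with the labels, the type of each edge and the sets $I_Q$. It is a union of cycles and of paths ending in $V\triangle V'$. From now on, $\sigma$ denotes the restriction of $(\sigma_x)$ to the vertices of the skeleton.

Let $j_Q:=|I_Q|$, and let $M_Q\le Cn$ be the number of flexible passages of $Q$. For a flexible passage $i$, set $s_i:=0$ if its two end ports have the same colour, and $s_i:=1$ otherwise. Colours alternate along a passage, so $s_i$ is the parity of its number $k_i$ of inner vertices. For $M_Q\ge1$, define
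\[
h_Q(u):=\binom{(j_Q-u)/2+M_Q-1}{M_Q-1}\quad\text{if }j_Q-u\in\{0,2,4,\dots\},
\]
and $h_Q(u):=0$ otherwise. If $M_Q=0$, set $h_Q:=1$.

\begin{lem}\label{lem:skeleton}
Conditionally on $\mathcal S$, the law of $\sigma$ is proportional to
\[
\mathbf 1\{\text{the two ports of each rigid dimer have the same colour}\}\ \prod_Qh_Q\Bigl(\sum_{i\text{ of }Q}s_i\Bigr),
\]
where the sum is over the flexible passages of $Q$.
\end{lem}

\begin{proof}
Fix $\mathcal S$ and a vector $\sigma$ satisfying the rigid constraints. To recover the full configuration, we must distribute each set $I_Q$ into ordered lists on the flexible passages of $Q$, with $k_i\equiv s_i\pmod2$, and choose $\sigma_x$ for $x\in I_Q$.

Every such choice is allowed. The new dimers are edges, by \eqref{eq:heavy} and because the ends of a flexible passage form an edge. Their colours alternate consistently. The label at each port of the skeleton is unchanged, so the resulting configuration again has skeleton $\mathcal S$.

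By \eqref{eq:passage}, the flexible passages of $Q$ have total weight $\theta^{M_Q+j_Q}\prod_i\bar w_{a_i,b_i}$, where $a_i,b_i$ are the ends of passage $i$. This depends only on $\mathcal S$. There are $h_Q(\sum_is_i)$ possible vectors $(k_i)$, and each gives $2^{j_Q}j_Q!$ choices.
\end{proof}

\subsection{Free passages}

The function $h_Q$ is not constant on its support. We now select a few passages on which it can be made constant.

A \emph{link} between adjacent active cells $Q,Q'$ is a vertex which is an end of a flexible passage of $Q$ and also of one of $Q'$. Fix an ordering of the vertices and let $\rho:=\lfloor n^{1/4}\rfloor$. The first $\rho$ links between $Q$ and $Q'$, or all of them if there are fewer, are called \emph{selected}.

In each active cell with $M_Q\ge1$, also choose one flexible passage uniformly at random, independently of everything else given $\mathcal S$. We call it the \emph{extra} passage. Let $D_Q$ consist of the extra passage and the flexible passages of $Q$ that end at a selected link. Then $|D_Q|\le2d\rho+1$.

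We drop the index $Q$ and write
\[
u:=\sum_{i\notin D}s_i,\qquad t:=\sum_{i\in D}s_i .
\]
Let $\beta>0$ be the constant fixed in \eqref{eq:beta} below. The cell is \emph{ample} if $j-u\ge\beta n$. For an ample cell, set
\[
z:=\Bigl(\frac{j-u}{j-u+2M}\Bigr)^{1/2},\qquad
g:=\min_{\substack{0\le t'\le|D|\\ t'\equiv j-u\ (2)}}z^{-t'}h(u+t'),\qquad
q:=\frac{g\,z^t}{h(u+t)}.
\]
Since $M\le Cn$, we have $z_0\le z<1$ for a constant $z_0>0$. For $t'$ as in the minimum,
\[
\frac{h(u+t'+2)}{z^2\,h(u+t')}=\frac{j-u-t'}{j-u}\cdot\frac{j-u+2M}{j-u-t'+2M-2}=1+O(\rho/n).
\]
Consequently,
\begin{equation}\label{eq:q}
1\ge q\ge1-C\rho^2/n\ge1-n^{-1/4}.
\end{equation}

Attach independent uniform variables $\xi_Q,\xi_i\in[0,1]$ to the active cells and to the flexible passages. A cell is \emph{successful} if it is ample and $\xi_Q\le q$. A passage $i$ of $Q$ is \emph{free} if $Q$ is successful, $i\in D_Q$, and either $s_i=1$ or $\xi_i\le z$.

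Let $\mathcal F$ be generated by the skeleton, the sets $D_Q$, the set of successful cells, the set of free passages, and the values $s_i$ of all flexible passages that are not free. The variables $\xi$ are not revealed.

\begin{defn}[Admissible flip]
For a set $W\subset V\cap V'$ of vertices of the skeleton, let $\partial W$ be the set of skeleton edges with exactly one end in $W$. We call $W$ an \emph{admissible flip} if $\partial W$ consists of free passages, an even number of which belong to each cell.
\end{defn}

The family of admissible flips is $\mathcal F$-measurable.

\begin{prop}[Parity representation]\label{prop:rep}
Conditionally on $\mathcal F$, the vector $\sigma$ is uniform on the set of solutions of the following equations.
\begin{enumerate}[(i)]
\item The two ports of each rigid dimer have the same colour.
\item For each flexible passage that is not free, $s_i$ has its revealed value.
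\item For each active cell $Q$, $\sum_{i\text{ of }Q}s_i\equiv j_Q\pmod2$.
\end{enumerate}
In particular, for every admissible flip $W$, the map $\sigma\mapsto\sigma+\mathbf 1_W$ preserves the conditional law.
\end{prop}

\begin{proof}
Given $\mathcal S$, the sets $D_Q$ are independent of $\sigma$. We multiply the weight in Lemma~\ref{lem:skeleton} by the probability of the revealed outcome, cell by cell.

In an unsuccessful cell all the $s_i$ are revealed, so the resulting factor is constant on the solution set. In a successful cell, $u$ is revealed, and hence so are $z$ and $g$. Let $A\subset D$ be the set of free passages. This outcome is possible exactly when $s_i=0$ on $D\setminus A$. When (iii) holds, the factor is
\[
h(u+t)\cdot q\cdot z^{|A|-t}(1-z)^{|D\setminus A|}=g\,z^{|A|}(1-z)^{|D\setminus A|},
\]
and otherwise it vanishes. This expression does not depend on $(s_i)_{i\in A}$, which proves the first assertion.

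Adding $\mathbf 1_W$ changes the relative colour of the two ports of a skeleton edge exactly when that edge is in $\partial W$. An admissible flip therefore permutes the solutions.
\end{proof}

We call a link \emph{free} if both of its passages are free. If $v$ is a free link between $Q$ and $Q'$, then $\partial\{v\}$ consists of one free passage of $Q$ and one of $Q'$.

\section{Good cells}\label{sect:good}

We show that adjacent cells are joined by free links with high probability. Let $Q^+$ be the set of vertices within $\|\cdot\|$-distance $\ell$ of $Q$.

\subsection{Dimers inside a cell}

\begin{lem}\label{lem:switch}
For every $\eta>0$ there exists $\eta'>0$ such that the following holds for large $\ell$. Let $V$ be a finite subset of $\Z^d$ or of $\T_L$ with $Z_V>0$, and let $U\subset Q\cap V$ satisfy $|U|\ge\eta n$. Under $\P_V$, conditionally on the dimers not contained in $Q^+$, the probability that $U$ contains fewer than $\eta'n$ dimers is at most $2^{-\eta'n}$.
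\end{lem}

\begin{proof}
Let $P_k$ be the conditional probability that $U$ contains exactly $k$ dimers, and suppose that $k\le\eta n/4$. In such a configuration, at least $\eta n/2$ vertices of $U$ have their partner in $Q^+\setminus U$. The set $Q^+$ meets a bounded number of cells. Hence there are at least $c\eta^2n^2$ ordered pairs $(u,v)$ of distinct vertices of $U$ whose partners $u',v'$ lie outside $U$ and in a common cell.

For such a pair, replace $\{u,u'\}$ and $\{v,v'\}$ by $\{u,v\}$ and $\{u',v'\}$. This respects the conditioning, produces exactly $k+1$ dimers in $U$, and multiplies the weight by at least $\kappa^{-2}$. The move can be undone once we know the ordered dimer $(u,v)$ and the vertex $u'$, for which there are at most $2(k+1)|Q^+|$ choices. Therefore
\[
c\eta^2n^2P_k\le C(k+1)\,n\,P_{k+1}.
\]
If $\eta'$ is small, this gives $P_k\le P_{k+1}/2$ for all $k\le3\eta'n$. The claim follows by iteration.
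\end{proof}

Let $\eta_1$ be the constant $\eta'$ of the lemma for $\eta=1$, and let $\alpha$ be the one for $\eta=\eta_1$. An active cell is \emph{rich} if it contains at least $\alpha n$ vertex-disjoint paths $a,x,y,b$ in which $\{a,x\}$ and $\{y,b\}$ are blue dimers and $\{x,y\}$ is a red dimer.

\begin{lem}\label{lem:rich}
Conditionally on the dimers of $\omega$ and $\omega'$ that are not contained in $Q^+$, an active cell $Q$ is rich with probability at least $1-e^{-cn}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:switch}, outside an event of exponentially small probability, $Q$ contains at least $\eta_1n$ blue dimers. Let $U$ contain one endpoint of each. Since $\omega'$ is independent of $\omega$, a second application of the lemma gives $\alpha n$ red dimers in $U$. Each of them, together with the blue dimers at its ends, forms one of the required paths, and these paths are disjoint.
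\end{proof}

\subsection{A Peierls estimate}

Set
\begin{equation}\label{eq:beta}
\beta:=\alpha p^3/24.
\end{equation}
A flexible passage $i$ is \emph{light} if $\xi_i\le z_0$.

\begin{defn}[Good cell]
An active cell $Q$ is \emph{good} if
\begin{enumerate}[(i)]
\item $j_Q-\sum_{i\text{ of }Q}s_i\ge\beta n$;
\item $\xi_Q\le1-n^{-1/4}$;
\item for every adjacent active cell $Q'$, some selected link between $Q$ and $Q'$ has two light passages.
\end{enumerate}
\end{defn}

Goodness does not depend on the choice of the extra passages. Whatever this choice, a good cell is ample by (i), and successful by (ii) and \eqref{eq:q}. This has two consequences.
\begin{enumerate}
\item[(P1)] Any two adjacent good cells are joined by a free link.
\item[(P2)] If the extra passage of a good cell is light, then it is free.
\end{enumerate}

\begin{prop}\label{prop:peierls}
There is $\varepsilon_\ell\to0$ as $\ell\to\infty$, uniform in $w,V,V'$ and the family of active cells, such that every set $S$ of active cells satisfies
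\[
\P(\text{no cell of }S\text{ is good})\le\varepsilon_\ell^{|S|}.
\]
\end{prop}

\begin{proof}
Condition on $(\omega,\omega')$, and let $Q$ be rich. Extend each of the paths $a,x,y,b$ by the red dimers at $a$ and at $b$. An extended path shares a dimer with at most two others. We may thus keep $\alpha n/3$ of them that share no dimers, and their labels are independent.

Suppose that the three dimers of the path are labelled $Q$ and that the red dimers at $a$ and $b$ are unlabelled. Then the path is a passage with two inner vertices, and it is flexible since $\bar w_{a,b}=1$. It contributes $2$ to the sum $j_Q-\sum_is_i=\sum_i(k_i-s_i)$, whose terms are non-negative.

Suppose instead that $\{a,x\}$ is labelled $Q$, that $\{x,y\}$ is labelled by a given adjacent active cell $Q'$, and that $\{y,b\}$ and the red dimer at $a$ are unlabelled. Then $x$ is a link between $Q$ and $Q'$.

Each of these patterns has probability at least $p^3/4$. By a binomial tail bound, with probability at least $1-Ce^{-cn}$ each occurs at least $\beta n$ times. Then (i) holds, and there are $\rho$ selected links to each active neighbour. At least $\rho/3$ of these links have pairwise disjoint pairs of passages, so (iii) fails with probability at most $2d(1-z_0^2)^{\rho/3}$. Including (ii), we obtain
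\begin{equation}\label{eq:richgood}
\P(Q\text{ is not good}\mid\omega,\omega')\le Cn^{-1/4}\qquad\text{if $Q$ is rich}.
\end{equation}

Given $(\omega,\omega')$, the goodness of $Q$ depends only on auxiliary variables attached to dimers, passages and cells within distance $C\ell$ of $Q$. Choose $S'\subset S$ with $|S'|\ge c|S|$, whose cells are at mutual distance at least a large constant times $\ell$. If no cell of $S'$ is good, then either half of them are not rich, or half of them are rich and not good.

Richness depends only on the dimers inside the cell. By Lemma~\ref{lem:rich} and successive conditioning, any $k$ given cells of $S'$ all fail to be rich with probability at most $e^{-cnk}$. By \eqref{eq:richgood} and conditional independence, they are all rich and not good with probability at most $(Cn^{-1/4})^k$. Summing over the subsets of $S'$ proves the claim, with $\varepsilon_\ell=Cn^{-c}$.
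\end{proof}

\section{Exponential mixing: proof of Theorem~\ref{thm:mixing}}\label{sect:mixing}

Let $V,V'$ be as in the theorem. We declare a cell active if $\widehat Q\subset B_R\setminus B_{R/2}$. All dimers touching $B_{R/2}$ are then unlabelled, and hence rigid.

\subsection{Reduction to a single strand}

Let $\mathcal E$ be the event that some admissible flip contains $V\cap B_{R/2}$. This event is $\mathcal F$-measurable. Such a flip exchanges $\omega_{R/2}$ and $\omega'_{R/2}$. By Proposition~\ref{prop:rep}, these two sets of dimers have the same conditional law given $\mathcal F$ on $\mathcal E$. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\P(\mathcal E^c)\le\delta_R .
\end{equation}

Choose a vertex of $V\cap B_{R/2}$ and a colour. Starting with that colour, follow blue and red dimers alternately until the walk returns to its starting point or leaves $B_R$. We call the walk a \emph{strand}, and we say that it is \emph{crossing} if it leaves $B_R$. There are at most $CR^d$ strands.

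\begin{lem}\label{lem:flip}
Suppose that there is a connected set $\mathcal G$ of good cells such that every crossing strand contains a free passage of a cell of $\mathcal G$. Then $\mathcal E$ occurs.
\end{lem}

\begin{proof}
Remove from the skeleton all free passages of the cells of $\mathcal G$. Let $W_0$ be the union of the components that meet $B_{R/2}$. By assumption, $W_0\subset V\cap B_R\subset V\cap V'$. Every vertex of $W_0$ therefore has degree two in the skeleton, so $|\partial W_0|$ is even. Moreover, $\partial W_0$ consists of free passages of cells of $\mathcal G$.

It follows that an even number of cells own an odd number of passages of $\partial W_0$. Pair these cells arbitrarily and join each pair by a path in $\mathcal G$. By (P1), we can fix one free link for each pair of adjacent cells of $\mathcal G$. Let $W_1$ be the set of these links that are used an odd number of times by the paths.

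In every cell, $\partial W_1$ and $\partial W_0$ have the same number of passages modulo two. Since $\partial(W_0\triangle W_1)=\partial W_0\triangle\partial W_1$, the set $W_0\triangle W_1$ is an admissible flip. It contains $V\cap B_{R/2}$, because links lie outside $B_{R/2}$.
\end{proof}

\subsection{Absorption of the crossing strands}

We use the following fact \cite[Lemma~2.23]{Kesten}; see also \cite{Timar}. Let $U\subset\Z^d$ be finite and $*$-connected. Let $\partial_{\rm ext}U$ be the set of points outside $U$ that are $*$-adjacent to $U$ and are joined to infinity by a nearest-neighbour path avoiding $U$. Then $\partial_{\rm ext}U$ is nearest-neighbour connected.

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Let $\Lambda$ be a large integer, chosen below independently of $\ell$. Group the cells into \emph{boxes}
\[
\mathsf B_b:=\Lambda mb+\{0,\dots,\Lambda m-1\}^d,\qquad b\in\Z^d,
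\]
which we identify with their indices. Let $\mathsf B_b^*$ be the union of $\mathsf B_b$ and the boxes $*$-adjacent to it. Set
\[
H:=\lfloor R/(10\Lambda m)\rfloor,\qquad \mathcal A:=\{b:7H\le|b|_\infty\le9H\}.
\]
We may assume that $H\ge10$, since otherwise \eqref{eq:goal} is trivial for suitable constants. For $b\in\mathcal A$, all cells of $\mathsf B_b^*$ are then active.

\emph{Step 1: a path of good boxes.}
Consider the planar rectangle of boxes $[7H,9H]\times[-H,H]\times\{0\}^{d-2}$. Either its sides $b_1=7H$ and $b_1=9H$ are joined by a nearest-neighbour path $\Gamma$ of boxes consisting of good cells, or its other two sides are joined by a $*$-path of boxes each containing a cell that is not good. By Proposition~\ref{prop:peierls}, the second case has probability at most
\[
(2H+1)(8\Lambda^d\varepsilon_\ell)^{2H}\le Ce^{-H}.
\]
In the first case, choose $\Gamma$ by a fixed rule, and let $\mathcal G$ be the connected component of good cells containing it.

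\emph{Step 2: fine boxes.}
Fix a starting vertex and a colour, and let $\gamma$ be the corresponding strand. A box $b\in\mathcal A$ is \emph{fine} if
\begin{enumerate}[(a)]
\item all cells of $\mathsf B_b^*$ are good;
\item if $\gamma$ is crossing and visits $\mathsf B_b$, then $\gamma$ contains a light passage of a cell of $\mathsf B^*_b$.
\end{enumerate}
Boxes outside $\mathcal A$ are not fine. We claim that, for every $\varepsilon>0$, choosing first $\Lambda$ and then $\ell$ large gives
\begin{equation}\label{eq:fine}
\P(\text{no box of }S\text{ is fine})\le\varepsilon^{|S|}\qquad\text{for all }S\subset\mathcal A.
\end{equation}

Choose $S'\subset S$ with $|S'|\ge3^{-d}|S|$ such that the sets $\mathsf B_b^*$, $b\in S'$, are disjoint. By Proposition~\ref{prop:peierls}, any $k$ given boxes of $S'$ all violate (a) with probability at most $((3\Lambda)^d\varepsilon_\ell)^k$.

For (b), condition on $(\omega,\omega')$, which determines $\gamma$. Dimers have length at most $Cm$. If $\gamma$ is crossing and visits $\mathsf B_b$, it therefore contains $c\Lambda$ disjoint triples of consecutive dimers inside $\mathsf B_b^*$. Suppose that the middle dimer of a triple is labelled by its midpoint cell and that the other two are unlabelled. Then the middle dimer is a flexible passage. This happens, with a light passage, with probability at least $pz_0/4$, independently for different triples. Hence any $k$ given boxes of $S'$ all violate (b) with probability at most $e^{-c\Lambda k}$.

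If no box of $S'$ is fine, then at least half of them violate the same condition. Summing over subsets gives \eqref{eq:fine}.

\emph{Step 3: separating surfaces.}
Let $\varphi(b)$ be the least number of fine boxes on a $*$-path from $\{|b|_\infty<7H\}$ to $b$. Suppose that $\varphi(b)<H$ for some $|b|_\infty\ge9H$. Then there is a self-avoiding $*$-path of $2H$ boxes in $\mathcal A$, starting at $|b|_\infty=7H$, of which at least $H$ are not fine. By \eqref{eq:fine}, this has probability at most
\[
CH^{d-1}3^{2dH}\,4^{H}\varepsilon^H\le Ce^{-H},
\]
once $\varepsilon$ is a small constant. This fixes $\Lambda$.

Outside this event, the sets $U_i:=\{b:\varphi(b)<i\}$, $1\le i\le H$, are $*$-connected and contained in $\{|b|_\infty<9H\}$. Every box of $\Sigma_i:=\partial_{\rm ext}U_i$ is fine and has $\varphi=i$. Thus the $\Sigma_i$ are disjoint connected sets of fine boxes.

Follow any $*$-path inwards from $\{|b|_\infty\ge9H\}$. Its first box that is $*$-adjacent to $U_i$ belongs to $\Sigma_i$: every earlier step starts at distance at least two from $U_i$, so it can be replaced by nearest-neighbour steps avoiding $U_i$. In particular, $\Gamma$ meets every $\Sigma_i$, and so does $\gamma$ if it is crossing.

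By (a), all cells of $\mathsf B^*_b$ with $b\in\Sigma_i$ therefore belong to $\mathcal G$. By (b), a crossing $\gamma$ contains light passages of at least $3^{-d}H$ different cells of $\mathcal G$.

\emph{Step 4: the extra passages.}
The events in the first three steps do not involve the extra passages. Conditionally on all the other variables, each of the light passages just found is the extra passage of its cell with probability at least $c/n$, independently for different cells. By (P2), it is then free. The conditional probability that none of them is free is therefore at most $\exp(-cH/n)$.

The set $\mathcal G$ does not depend on the strand. A union bound over the strands and Lemma~\ref{lem:flip} give
\[
\P(\mathcal E^c)\le CR^d\bigl(e^{-H}+e^{-cH/n}\bigr).
\]
Since $H\ge cR/\ell$ and $n\le C\ell^d$, this proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unique}]
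The range is finite, so any subsequential limit of the measures on cubes of even side is a Gibbs measure. Under any Gibbs measure, or under $\P_L$ for large $L$, condition on the dimers not contained in $B_{R+\bar\ell}$. The conditional law is $\P_V$ for some $V\supset B_R$. By Theorem~\ref{thm:mixing}, any two such laws give expectations of $F$ that differ by at most $2\|F\|_\infty\delta_R$. All the assertions follow.
\end{proof}

\section{Deconfinement: proof of Theorem~\ref{thm:deconf}}\label{sect:deconf}

In this section, constants may depend on $w$. We write $\E_L^{a,b}$ for the expectation in the dimer model on $\T_L\setminus\{a,b\}$. As in the preceding proof, conditioning on the dimers outside a box allows us to apply Theorem~\ref{thm:mixing} on the torus, around any centre, for $R\le L/4$.

The idea is to move one monomer step by step. The cost of a step is a ratio of local expectations, and a symmetry forces this ratio to tend to one far from the other monomer.

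For nearest neighbours $x,x'$, let $Y$ be the set of vertices $y\notin\{x,x'\}$ within $\|\cdot\|$-distance $2\ell/3$ of both. For $v\in\{x,x'\}$, define
\[
f_v(\omega):=\sum_{y\in Y}\frac{\mathbf 1\{\{v,y\}\in\omega\}}{w_{v,y}}\in[0,1].
\]

\begin{lem}\label{lem:move}
The function $\Cc_L$ is strictly positive. For all nearest neighbours $x,x'\in\T_L\setminus\{0\}$,
\begin{equation}\label{eq:move}
\Cc_L(x)\,\E_L^{0,x}[f_{x'}]=\Cc_L(x')\,\E_L^{0,x'}[f_x],
\end{equation}
and both expectations belong to $[c,1]$.
\end{lem}

\begin{proof}
Suppose that $\Cc_L(x)>0$. Removing the dimer at $x'$ shows that
\[
\Cc_L(x)\,\E_L^{0,x}[f_{x'}]=\frac1{Z_{\T_L}}\sum_{y\in Y\setminus\{0\}}Z_{\T_L\setminus\{0,x,x',y\}}.
\]
The right-hand side is symmetric in $x$ and $x'$.

By Lemma~\ref{lem:switch}, with probability at least $1/2$ every cell within distance $\ell$ of $x'$ contains at least two dimers. On this event, let $u$ be the partner of $x'$, and choose a dimer $\{y,v\}\ne\{x',u\}$ in the midpoint cell of $\{x',u\}$. Replace these two dimers by $\{x',y\}$ and $\{u,v\}$. Then $y\in Y$, the weight is multiplied by at least $\kappa^{-2}$, and the map is at most $C$-to-one. Hence $\E_L^{0,x}[f_{x'}]\ge c$.

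The right-hand side above is thus positive, which implies $\Cc_L(x')>0$ and \eqref{eq:move}. Finally, $\Cc_L(e_1)>0$, and $\T_L\setminus\{0\}$ is connected by nearest-neighbour steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deconf}]
The map $v\mapsto x+x'-v$ preserves the weights and the set $Y$, and exchanges $x$ and $x'$. Consequently,
\[
\E_L^{0,x'}[f_x]=\E_L^{x+x',\,x}[f_{x'}].
\]
The measures $\E_L^{0,x}$ and $\E_L^{x+x',x}$ both have a monomer at $x$. Their second monomers are at $\ell^\infty$ distance at least $|x|_\infty-1$ from $x$. We apply Theorem~\ref{thm:mixing} with centre $x$ and $R=|x|_\infty/2$. Together with Lemma~\ref{lem:move}, which also covers bounded $|x|$, this gives
\begin{equation}\label{eq:step}
|\log\Cc_L(x')-\log\Cc_L(x)|\le Ce^{-c|x|_1}.
\end{equation}
Let $\lambda_L:=\Cc_L(L/2,\dots,L/2)$. Summing \eqref{eq:step} along a path on which the distance to the origin increases at every step yields
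\begin{equation}\label{eq:far}
|\log\Cc_L(x)-\log\lambda_L|\le Ce^{-c|x|_1}\qquad\text{for all }x\ne0.
\end{equation}
The origin is covered by exactly one dimer, so $\sum_yw_{0,y}\Cc_L(y)=1$. With \eqref{eq:far}, this shows that $c\le\Cc_L(x)\le C$, uniformly in $L$ and $x$.

It remains to compare different tori. Let $L\le L'$ and $0<|x|_\infty\le L/10$. We have
\[
\Cc_L(e_1)=\P_L(\{0,e_1\}\in\omega)/w_{0,e_1}.
\]
By \eqref{eq:move}, the ratio $\Cc_L(x)/\Cc_L(e_1)$ is a product of at most $CL$ ratios of local expectations, all bounded below. For large $L$, the monomers and observables involved lie in $B_{L/8}$. By Theorem~\ref{thm:mixing} with centre $0$ and $R=L/4$, each of these expectations changes by at most $Ce^{-cL}$ when $L$ is replaced by $L'$. Therefore
\[
|\log\Cc_L(x)-\log\Cc_{L'}(x)|\le Ce^{-cL}.
\]
Taking $x=\lfloor L/10\rfloor e_1$ and using \eqref{eq:far} gives $|\log\lambda_L-\log\lambda_{L'}|\le Ce^{-cL}$. Thus $\lambda_L$ converges exponentially fast to some $\lambda>0$. Since $|x|_1\le dL/2$ on $\T_L$, the theorem follows from \eqref{eq:far}.
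\end{proof}

\section{Parity sectors: proof of Theorem~\ref{thm:sectors}}\label{sect:sectors}

\begin{proof}
We start with the second assertion. The sector can be computed on the hyperplanes $\{x_i=L/2+1/2\}$, so it is determined by the dimers not contained in $B_{L/4+\bar\ell}$. Inside this box, both $\P_L(\,\cdot\mid\Phi=\phi)$ and $\mu$ are therefore mixtures of measures $\P_V$ with $V\supset B_{L/4}$. Theorem~\ref{thm:mixing} gives the claim.

For \eqref{eq:sectors}, use the representation with $V=V'=\T_L$ and all cells active. For nearby vertices $u,v$, let $\chi(u,v)\in\F_2^d$ record which of the hyperplanes $\{x_i=1/2\}$ are crossed by the short segment from $u$ to $v$. Then $\Phi(\omega)=\sum_{\{u,v\}\in\omega}\chi(u,v)$.

Fix a vertex $o_Q$ in each cell. For $u,v\in\widehat Q$ we have $\chi(u,v)=\chi(o_Q,u)+\chi(o_Q,v)$. The blue dimers in the flexible passages of $Q$ cover each vertex of $I_Q$ once and each blue end port once. Their contribution to $\Phi(\omega)$ is therefore
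\[
\sum_{x\in I_Q}\chi(o_Q,x)+\sum_{v}\chi(o_Q,v),
\]
where $v$ runs over the vertices of the blue end ports of these passages. In particular, $\Phi(\omega)$ is a function of $(\mathcal S,\sigma)$. Changing $\sigma_v$ at a link $v$ between $Q$ and $Q'$ adds
\[
\chi(o_Q,v)+\chi(o_{Q'},v)=\chi(o_Q,o_{Q'}).
\]

Now take a simple cycle of good cells. By (P1), we may choose a free link between each two consecutive cells. These links form an admissible flip, which adds to $\Phi(\omega)$ the winding vector of the cycle modulo two. The existence of an admissible flip made of links and adding a prescribed vector is an $\mathcal F$-measurable event. When such a flip exists for each of $e_1,\dots,e_d$, Proposition~\ref{prop:rep} shows that $\Phi(\omega)$ is conditionally uniform on $\F_2^d$.

It therefore suffices to bound the probability that no simple cycle of good cells has winding vector $\pm e_1$. The cells form a torus of side $J:=\lfloor L/m\rfloor$. It contains the $J^{d-2}$ disjoint cylinders
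\[
(\Z/J\Z)\times\{1,\dots,\lfloor J/2\rfloor\}\times\{y\},\qquad y\in(\Z/J\Z)^{d-2}.
\]
If the required cycle does not exist, then by planar duality each cylinder is crossed, from one boundary circle to the other, by a $*$-path of cells that are not good. Each such path has at least $\lfloor J/2\rfloor$ cells. Applying Proposition~\ref{prop:peierls} to the union of their initial segments bounds the probability by
\[
\Bigl(J\,(8\varepsilon_\ell)^{\lfloor J/2\rfloor}\Bigr)^{J^{d-2}}\le\exp\bigl(-cJ^{d-1}\bigr).
\]
The other directions are treated in the same way, and $J\ge cL/\ell$. This proves \eqref{eq:sectors}.
\end{proof}

\end{document}
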